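\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\lat{\ensuremath{\mathrm{lat}}}
\newcommand\bip{\ensuremath{\mathrm{bip}}}

\title{The number of finite lattices and their typical structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $L$ be a finite partially ordered set. It is a {\it lattice} if any two of its elements have a least upper bound and a greatest lower bound. Write $\lat(n)$ for the number of lattices on $n$ elements. Klotz and Lucht (1971) and Kleitman and Winston (1980) showed that $\log_2 \lat(n)$ lies between $0.35n^{3/2}$ and $2.62n^{3/2}$ for large $n$. We determine the constant by proving that $\lat(n)=2^{(\sqrt2/4+o(1))n^{3/2}}$. We also show that almost every lattice consists, apart from $o(n)$ elements, of two antichains of nearly equal size, and that the largest number of covering pairs in an $n$-element lattice is $(1+o(1))(n/2)^{3/2}$.
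\end{abstract}

\section{Introduction}

Let $L$ be a finite partially ordered set. We call $L$ a \emph{lattice} if any two elements $x,y$ have a least upper bound $x\vee y$ and a greatest lower bound $x \wedge y$. Write
\[
\lat(n)
\]
for the number of lattices on the set $[n]=\{1,\dots,n\}$. We say that $y$ \emph{covers} $x$, and write $x\lessdot y$, if $x<y$ and no element lies strictly between them. The pair $(x,y)$ is then a \emph{covering pair}. The covering pairs are the edges of the Hasse diagram, and they determine $L$.

For arbitrary partial orders, Kleitman and Rothschild \cite{kr} proved that there are $2^{n^2/4+o(n^2)}$ of them on $[n]$ and that almost all have three levels. Lattices are much rarer. The classical bounds on their number are as follows.

\begin{theorem}[Klotz, Lucht \cite{kl}; Kleitman, Winston \cite{kw80}]\label{old}
With $\alpha\approx 6.11343$,
\[
2^{(\sqrt2/4+o(1))n^{3/2}}\leq \lat(n)\leq \alpha^{(1+o(1))n^{3/2}}.
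\]
\end{theorem}

The proof of the upper bound is one of the earliest container arguments (see \cite{survey}). The two exponents differ by a factor of more than seven, and to our knowledge the correct constant has remained unknown. Our main result is that the lower bound is the truth.

\begin{theorem}\label{main}
As $n\to\infty$,
\[
\lat(n)=2^{(1+o(1))(n/2)^{3/2}}=2^{(\sqrt2/4+o(1))n^{3/2}}.
\]
\end{theorem}

Since $n!=2^{o(n^{3/2})}$, the same formula counts lattices up to isomorphism. It also counts semilattices, because a finite meet-semilattice is a lattice with its top element removed.

The proof describes a typical lattice as well. The next statement is an approximate counterpart of the three-level theorem of Kleitman and Rothschild.

\begin{theorem}\label{typical}
All but $o(\lat(n))$ of the lattices on $[n]$ have the following properties.
\begin{enumerate}[(i)]
\item There are $(\frac12+o(1))(n/2)^{3/2}$ covering pairs, and all but $o(n)$ elements belong to $(\frac12+o(1))(n/2)^{1/2}$ of them.
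\item There are disjoint antichains $A'$ and $B'$, each of size $(\frac12+o(1))n$, such that all but $o(n^{3/2})$ covering pairs lie in $A'\times B'$.
\end{enumerate}
\end{theorem}

There are two ingredients. The first says that every lattice, whatever its height, has nearly all of a dense Hasse diagram running from one set to its complement.

\begin{theorem}\label{two parts}
For every lattice on $[n]$ there is a partition $[n]=A\cup B$ such that all but at most $9n^{4/3}$ covering pairs lie in $A\times B$. Moreover, the maximum number of covering pairs in a lattice on $[n]$ is $(1+o(1))(n/2)^{3/2}$.
\end{theorem}

We regard a subset of $A\times B$ as a bipartite graph. Let $\bip(A,B)$ be the number of such graphs that are $C_4$-free, and let $\bip(n)$ be the maximum of $\bip(A,B)$ over all partitions $[n]=A\cup B$. Theorem \ref{two parts} ties the two counting functions together.

\begin{proposition}\label{sandwich}
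For $n\geq 3$,
\[
\bip(n-2)\leq \lat(n)\leq 2^{O(n^{4/3}\log n)}\,\bip(n).
\]
\end{proposition}

Kleitman and Winston \cite{kw82} proved that there are at most $2^{1.082n^{3/2}}$ $C_4$-free graphs on $[n]$ for large $n$, and Balogh and Wagner \cite{bw} slightly improved their constant. Very recently Yang \cite{yang1} answered a question of Erd\H{o}s by showing that the number is $2^{(1/2+o(1))n^{3/2}}$, and he extended the upper bound to $K_{s,t}$-free graphs in \cite{yang2}. This is the closest earlier work. Yang's count and Proposition \ref{sandwich} give Theorem \ref{main} as an upper bound with $1/2$ in place of $\sqrt2/4$. To reach the correct constant we need a bipartite counterpart of his theorem, which is our second ingredient.

\begin{theorem}\label{bipartite}
Uniformly over all partitions $[n]=A\cup B$,
\[
\log_2\bip(A,B)\leq \frac{|A|\sqrt{|B|}+|B|\sqrt{|A|}}{2}+o(n^{3/2}).
\]
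\end{theorem}

We prove Theorem \ref{bipartite} in full, in the stable form that Theorem \ref{typical} requires. We use no result of \cite{yang1,yang2}, and we claim no priority for ideas that the proofs may share.

The starting point is the idea that Palmer, Tait, Timmons and Wagner \cite{pttw}, following \cite{kw82}, applied to hypergraphs of girth five: a neighborhood is an independent set in the auxiliary graph of paths of length two, and that graph is locally dense. (Spiro and Verstra\"ete \cite{sv} corrected the counting bound stated in \cite{pttw}. We use only the method.) This places each $C_4$-free graph almost entirely inside one of a few sparse host graphs. We then refine the hosts until their $C_4$-free subgraphs correspond, up to a few edges, to matchings in another graph.

The appearance of matchings is explained by a construction of Morris and Saxton \cite{ms}, based on one of Saxton and Thomason \cite{st}. Double every vertex in the incidence graph of a projective plane, and replace each edge by any of the seven matchings of $K_{2,2}$. This yields $7^{(1+o(1))(n/4)^{3/2}}$ bipartite $C_4$-free graphs. The resulting constant $\frac18\log_27=0.3509\ldots$ is only just below $\sqrt2/4=0.3535\ldots$, so matchings have to be counted quite accurately.

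Section \ref{notation} collects notation and tools. Section \ref{covers section} treats covering pairs and proves Theorem \ref{two parts} and Proposition \ref{sandwich}. The bound on matchings is in Section \ref{matching section}, and Theorem \ref{bipartite} is proved in Section \ref{bipartite section}. In Section \ref{lattice section} we deduce Theorems \ref{main} and \ref{typical}.

\section{Notation and preliminaries}\label{notation}

All graphs are simple, and $\log$ is the natural logarithm. We write $N_G(v)$ and $d_G(v)$ for the neighborhood and the degree of $v$, and we often identify a graph with its edge set. All asymptotic estimates are uniform in the partition $[n]=A\cup B$. Put
\begin{equation}\label{phi}
\phi(A,B)=\frac{|A|\sqrt{|B|}+|B|\sqrt{|A|}}{2}\leq \sqrt{|A||B|}\,\sqrt{n/2}\leq (n/2)^{3/2}.
\end{equation}
A $C_4$-free graph $G\subseteq A\times B$ satisfies $\sum_{y\in B}d_G(y)(d_G(y)-1)\leq|A|^2$. By the Cauchy--Schwarz inequality this gives the K\H{o}v\'ari--S\'os--Tur\'an bound
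\begin{equation}\label{kst}
e(G)\leq |A|\sqrt{|B|}+|B|.
\end{equation}
Conversely, incidence graphs of projective planes and the density of the primes give bipartite $C_4$-free graphs on $n$ vertices with $(1-o(1))(n/2)^{3/2}$ edges. Taking all their subgraphs, we get
\begin{equation}\label{lower}
\bip(n)\geq 2^{(1-o(1))(n/2)^{3/2}}.
\end{equation}

We use two container statements. The first is the lemma of Kleitman and Winston, whose short proof we recall.

\begin{lemma}[Kleitman, Winston \cite{kw82}]\label{kw}
Let $R>1$, $0<\beta<1$ and $q=\lceil \beta^{-1}\log n\rceil$. Let $F$ be a graph on at most $n$ vertices in which every set $U$ with $|U|\geq R$ contains a vertex with at least $\beta|U|$ neighbors in $U$. Then there are at most $(n+1)^q$ sets, each of size at most $R+q$, such that every independent set of $F$ lies in one of them.
\end{lemma}
\begin{proof}
Order the vertices. Given an independent set $I$, start with $U=V(F)$. While $|U|\geq R$, take the first vertex $v$ of maximum degree in $F[U]$. If $v\notin I$, delete $v$ from $U$. If $v\in I$, record $v$ and delete it together with its neighbors. Each recorded vertex shrinks $U$ by a factor of at least $1-\beta$, so the set $I_0$ of recorded vertices has size at most $q$. The whole process can be replayed from $I_0$. Thus $I_0$ determines the final set $U$, and $I\subseteq I_0\cup U$.
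\end{proof}

The second is the hypergraph container lemma \cite{bms,st}. We quote the $4$-uniform case of the version proved in \cite{mss}, as stated in \cite[Section 3]{survey}. Here $\Delta_j(\mathcal H)$ is the largest number of edges of $\mathcal H$ containing a given set of $j$ vertices.

\begin{theorem}[\cite{survey,mss}]\label{container}
Let $b,r$ be positive integers, and let $\mathcal H$ be a $4$-uniform hypergraph on $v$ vertices with
\[
\Delta_j(\mathcal H)\leq \left(\frac bv\right)^{j-1}\frac{e(\mathcal H)}{r}\qquad\text{for } 1\leq j\leq 4.
\]
Then each set $I_0$ of vertices can be assigned a set $C(I_0)$ of at most $v-2^{-20}r$ vertices, so that every independent set $I$ lies in $C(I_0)$ for some $I_0\subseteq I$ with $|I_0|\leq 3b$.
\end{theorem}

We end the section with two simple facts about lattices.

\begin{lemma}\label{basic}
The following statements and their duals hold in every lattice.
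\begin{enumerate}[(a)]
\item If $y$ covers two distinct elements $x$ and $w$, then $y=x\vee w$. In particular, at most one element covers both $x$ and $w$.
\item If $x<x'$, then there are no elements $y,w,z$, distinct or not, with $x\lessdot y$, $w\lessdot y$, $w\lessdot z$ and $x'\lessdot z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the elements $x$ and $w$ are incomparable. Hence $x<x\vee w\leq y$, and so $x\vee w=y$.

For (b), suppose that $y,w,z$ exist. Since $x<x'<z$, the element $z$ does not cover $x$. Therefore $w\neq x$, and (a) gives $y=x\vee w\leq z$. Now $w<y\leq z$ and $w\lessdot z$ force $y=z$. So $z$ covers $x$, a contradiction.
\end{proof}

\section{Covering pairs and the proof of Theorem \ref{two parts}}\label{covers section}

The idea is to prune the covering pairs to a subgraph of large minimum degree, and then to find many large disjoint sets in the lattice.

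\begin{proof}[Proof of Theorem \ref{two parts}]
Let $d=\lceil 2n^{1/3}\rceil$, so that $2\leq d\leq 3n^{1/3}$. Let $A$ be the set of elements that are covered by at least $d$ elements, and let $B=[n]\setminus A$. At most $nd$ covering pairs have their lower element in $B$. For the first assertion it is enough to show that at most $2nd$ covering pairs have their upper element in $A$.

Suppose not. These pairs form a bipartite graph between a copy of $[n]$ and a copy of $A$, with at most $2n$ vertices and more than $2nd$ edges. Repeatedly deleting vertices of degree less than $d$ leaves a nonempty subgraph of minimum degree at least $d$. Hence some element $y$ covers distinct elements $x_1,\dots,x_d$, each of which is covered by at least $d$ elements of $A$.

Write $U(x)=\{z: z\geq x\}$. By Lemma \ref{basic}(a) we have $U(x_i)\cap U(x_{i'})=U(y)$ for $i\neq i'$. So the $d$ sets $U(x_i)\setminus U(y)$ are pairwise disjoint.

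Fix $i$, and choose distinct $y_1,\dots,y_{d-1}\in A\setminus\{y\}$ that cover $x_i$. Each $y_j$ is incomparable with $y$, so an element of $U(y)$ that covers $y_j$ must equal $y_j\vee y$. Also, for each $j'<j$ at most one element covers both $y_j$ and $y_{j'}$. Thus at least $d-j$ elements cover $y_j$, lie outside $U(y)$, and cover none of $y_1,\dots,y_{j-1}$. All of them lie in $U(x_i)$. It follows that
\[
|U(x_i)\setminus U(y)|\geq \sum_{j=1}^{d-1}(d-j)=\binom d2 .
\]
Summing over $i$ gives $n\geq d\binom d2\geq d^3/4\geq 2n$, which is absurd.

By Lemma \ref{basic}(a), the covering pairs in $A\times B$ form a $C_4$-free graph. Averaging (\ref{kst}) with its mirror image and using (\ref{phi}), we find that the lattice has at most $(n/2)^{3/2}+O(n^{4/3})$ covering pairs.

For the lower bound, take any partition $[n-2]=A\cup B$ and any $C_4$-free graph $G\subseteq A\times B$. Put $x<y$ for $(x,y)\in G$, and add $n-1$ as a bottom element and $n$ as a top element. Two vertices of $G$ have at most one common neighbor, so the result is a lattice $L_G$. Every edge of $G$ is a covering pair of $L_G$, and $G$ can have $(1-o(1))(n/2)^{3/2}$ edges.
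\end{proof}

\begin{proof}[Proof of Proposition \ref{sandwich}]
For a fixed partition of $[n-2]$ the map $G\mapsto L_G$ is injective, which gives the first inequality. For the second, a lattice is determined by the partition from Theorem \ref{two parts}, the at most $9n^{4/3}$ covering pairs outside $A\times B$, and the $C_4$-free graph of covering pairs inside $A\times B$.
\end{proof}

\section{Counting matchings}\label{matching section}

For a graph $H$, let $Z(H)$ be the number of matchings of $H$, including the empty one. Let $\iota(H)$ be the number of \emph{isolated edges}, that is, components isomorphic to $K_2$. Put
\[
\Psi(H)=\frac12\sum_{v\in V(H)}\sqrt{d_H(v)}.
\]
Every matching of $H$ has at most $\Psi(H)$ edges, and in particular $\iota(H)\leq\Psi(H)$.

\begin{theorem}\label{matching}
There is a constant $\eta>0$ such that every graph $H$ satisfies
\[
\log_2 Z(H)\leq (1-\eta)\Psi(H)+\eta\,\iota(H)\leq \Psi(H).
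\]
\end{theorem}

We argue by induction. A \emph{reduction} of $H$ is a list $H_1,\dots,H_m$ of graphs, possibly with repetitions, such that $Z(H)\leq\sum_i Z(H_i)$. We require each $H_i$ to have fewer vertices than $H$, and to arise from $H$ either by deleting vertices or by suppressing vertices of degree two. The \emph{cost} of the reduction is $\sum_i 2^{\Psi(H_i)-\Psi(H)}$.

\begin{lemma}\label{reduction}
A connected graph $H$ with at least three vertices and maximum degree $\Delta$ has a reduction with $m\leq\Delta+2$ and cost at most $\kappa_\Delta=\min\{0.998,\ 3\cdot2^{-\sqrt\Delta/2}\}$.
\end{lemma}
\begin{proof}
Let $\delta_j=(\sqrt j-\sqrt{j-1})/2$, which decreases with $j$. For any vertex $v$,
\[
Z(H)=Z(H-v)+\sum_{w\in N(v)}Z(H-v-w).
\]
We call this reduction the \emph{expansion at $v$}. Fix $\delta$ with $0\leq\delta\leq\delta_\Delta$. Deleting $v$ lowers $\Psi$ by $\frac12\sqrt{d(v)}+\sum_{w\in N(v)}\delta_{d(w)}$. Deleting a neighbor $w$ afterwards lowers it further by at least $\frac12\sqrt{d(w)-1}+(d(w)-1)\delta$. So the cost of the expansion is at most
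\begin{equation}\label{cost}
\Big(1+\sum_{w\in N(v)}t_{d(w)}\Big)\,2^{-\frac12\sqrt{d(v)}-\sum_{w\in N(v)}\delta_{d(w)}},
\qquad\text{where } t_j=2^{-\frac12\sqrt{j-1}-(j-1)\delta}.
\end{equation}

\medskip
\noindent\emph{Case 1: $\Delta\geq5$.} Expand at a vertex $v$ of degree $\Delta$. Suppose that $t_j\leq\lambda\delta_j\log 2$ for all $j\leq\Delta$, and put $s=\log 2\sum_{w\in N(v)}\delta_{d(w)}$. Then (\ref{cost}) is at most
\[
(1+\lambda s)e^{-s}\,2^{-\sqrt\Delta/2}\leq \lambda e^{1/\lambda-1}\,2^{-\sqrt\Delta/2}.
\]
We use the following values.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$\Delta$ & $\delta$ & $\max_{j \leq \Delta} t_j/(\delta_j\log2)$ & $\lambda$ & $\lambda e^{1/\lambda-1}$ & cost\\ \hline
$5$ & $\delta_5$ & $4.72\ldots$ (at $j=3$) & $4.73$ & $<2.151$ & $<0.992$\\
$6,7,8$ & $\delta_8$ & $4.89\ldots$ (at $j=3$) & $5$ & $<2.247$ & $<0.962$\\
$\geq9$ & $0$ & $6.31\ldots$ (at $j=8$) & $6.4$ & $<2.753$ & $<0.974$
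\end{tabular}
\end{center}
The first two rows are finite checks. In the last row the ratio is $\frac{2}{\log 2}(x+\sqrt{x^2+1})2^{-x/2}$ with $x=\sqrt{j-1}$. Its logarithmic derivative in $x$ is $1/\sqrt j-\frac12\log 2$, so the maximum occurs at $j=8$ or $j=9$. In each row the cost is at most $\kappa_\Delta$.

\medskip
From now on $\Delta\leq4$, so $\kappa_\Delta=0.998$. We take $\delta=\delta_4$. To four decimal places,
\[
(\delta_1,\dots,\delta_4)=(0.5,\ 0.2071,\ 0.1589,\ 0.1340),\qquad
(t_1,\dots,t_4)=(1,\ 0.6444,\ 0.5087,\ 0.4152).
\]

\noindent\emph{Case 2: some vertex $v$ of degree $a\geq2$ has no neighbor of degree two.} Expand at $v$. The expression (\ref{cost}) does not decrease when a value $d(w)\in\{1,4\}$ is replaced by $3$. Indeed, the first factor always lies between $1.92$ and $5$. Replacing $4$ by $3$ multiplies it by more than $1.018$, and divides the second factor by less than $1.018$. Replacing $1$ by $3$ divides it by less than $1.26$, and multiplies the second factor by more than $1.26$. So the cost is at most $(1+at_3)2^{-\sqrt a/2-a\delta_3}$. For $a=2,3,4$ this is less than $0.992$, $0.997$, $0.977$, respectively.

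\medskip
\noindent\emph{Case 3: every vertex of degree at least two has a neighbor of degree two.} Then there are adjacent vertices $w,w'$ of degree two. Let $x,x'$ be their other neighbors. If $d(x)=4$, the expansion at $w$ has cost at most $(1+t_2+t_4)2^{-\sqrt2/2-\delta_2-\delta_4}<0.997$, and similarly if $d(x')=4$. So assume that $a=d(x)\leq3$ and $a'=d(x')\leq3$. Put $H'=H-w-w'$.

If $x=x'$, then $Z(H)=2Z(H')+2Z(H'-x)$. The cost is $4\cdot2^{-3\sqrt2/2}<0.92$ when $a=2$, and at most $2(1+t_2)2^{-\sqrt2-\delta_2-\delta_3}<0.96$ when $a=3$.

If $x\neq x'$, then
\begin{equation}\label{path}
Z(H)=2Z(H')+Z(H'-x)+Z(H'-x')+Z(H'-x-x').
\end{equation}
Suppose first that $xx'$ is not an edge. Let $H_1$ and $H_2$ be obtained by replacing the path $xww'x'$ with a path of length one and of length two. These graphs are simple, and (\ref{path}) says that $Z(H)=Z(H_1)+Z(H_2)$. The cost is $2^{-\sqrt2}+2^{-\sqrt2/2}<0.988$.

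Finally, suppose that $xx'$ is an edge. Expanding at $x$ in $H'-x'$ and in $H'$ gives
\[
Z(H'-x')\leq\sum_{z\in N_{H'}(x)}Z(H'-x-z)=Z(H')-Z(H'-x).
\]
Hence $Z(H)\leq 3Z(H')+Z(H'-x-x')$ by (\ref{path}). The cost is at most
\[
2^{-\sqrt2}\left(3\cdot2^{-\delta_a-\delta_{a'}}+2^{-(\sqrt a+\sqrt{a'})/2-(a+a'-4)\delta_4}\right).
\]
For $(a,a')=(2,2),(2,3),(3,3)$ this is less than $0.986$, $0.989$, $0.997$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matching}]
The ratio $\log(\Delta+2)/\log(1/\kappa_\Delta)$ is bounded. So we can fix $0<\eta<1/6$ with $(\Delta+2)^{6\eta}\kappa_\Delta^{1-6\eta}\leq1$ for all $\Delta\geq 2$.

We use induction on the number of vertices. The inequality holds for graphs with at most two vertices, and both sides are additive over components. So let $H$ be connected with at least three vertices. Take the reduction from Lemma \ref{reduction} and put $g_i=\Psi(H)-\Psi(H_i)$.

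We claim that $\iota(H_i)\leq5g_i$. If $H_i$ arises by deleting vertices, then each of its isolated edges has an end of degree at least two in $H$. This end contributes at least $\delta_2>1/5$ to $g_i$. If $H_i$ arises by suppression, then it is connected and $g_i\geq\sqrt2/2$. This proves the claim.

By induction and the concavity of $x^{1-6\eta}$,
\[
Z(H)\leq2^{(1-\eta)\Psi(H)}\sum_{i=1}^m2^{-(1-6\eta)g_i}\leq2^{(1-\eta)\Psi(H)}\,m^{6\eta}\kappa_\Delta^{1-6\eta}\leq2^{(1-\eta)\Psi(H)}.\qedhere
\]
\end{proof}

\section{Counting bipartite $C_4$-free graphs}\label{bipartite section}

In this section $n$ is large and a partition $[n]=A\cup B$ is fixed. Put
\[
\Lambda=\log n,\qquad \mu=n^{3/2}/\Lambda^2,\qquad D=3\sqrt n\,\Lambda^2,\qquad h=\lceil\Lambda^8\rceil,\qquad k=3h^3.
\]
A set of $O(\mu)$ edges can be chosen in $e^{O(\mu\Lambda)}=2^{o(n^{3/2})}$ ways.

\subsection{Host graphs}

We first apply Lemma \ref{kw} to neighborhoods. As in \cite{bw}, the auxiliary graph is built from a sparse subgraph, so that it is cheap to specify.

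\begin{lemma}\label{first host}
There is a family of $e^{O(\mu\Lambda)}$ graphs $\Gamma\subseteq A\times B$, each of maximum degree at most $D$, such that every $C_4$-free $G\subseteq A\times B$ satisfies $|G\setminus\Gamma|=O(\mu)$ for some $\Gamma$ in the family.
\end{lemma}
\begin{proof}
Let $d=\lceil\sqrt n/\Lambda^2\rceil$, and let $Y$ be the set of vertices of degree at least $d$ in $G$. For each $y\in Y$ choose a set $R_y$ of $d$ neighbors of $y$. Let $F$ be the graph on $Y$ in which $y$ and $y'$ are adjacent when $R_y\cap R_{y'}\neq\emptyset$.

Let $U\subseteq Y$ with $|U|\geq2n/d$, and let $u_z$ be the number of $y\in U$ with $z\in R_y$. Two of the sets $R_y$ share at most one vertex, so by convexity
\[
e(F[U])=\sum_{z\in[n]}\binom{u_z}{2}\geq n\binom{|U|d/n}{2}\geq\frac{|U|^2d^2}{4n}.
\]
Thus Lemma \ref{kw} applies with $R=2n/d$ and $\beta=1/(2\Lambda^4)$. It gives $e^{O(\Lambda^6)}$ sets of size at most $D$, and they depend only on $F$.

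For each vertex $x$, the set $\{y\in N_G(x)\cap Y: x\notin R_y\}$ is independent in $F$, because an edge of $F$ inside it would give a $4$-cycle through $x$. Let $C_x$ be one of our sets that contains it. Define
\[
\Gamma=\{(x,y)\in A\times B:\ y\in C_x\text{ and }x\in C_y\}.
\]
Then $\Gamma$ has maximum degree at most $D$. An edge $xy$ of $G\setminus\Gamma$ has an end outside $Y$, or has $x\in R_y$ or $y\in R_x$. There are at most $nd=O(\mu)$ such edges. Finally, $Y$ and the sets $R_y$ can be chosen in at most $(n^d+1)^n$ ways, and then the sets $C_x$ in $e^{O(n\Lambda^6)}$ ways.
\end{proof}

Next we shrink the hosts until a sparse set of pairs of edges accounts for all of their $4$-cycles. The greedy choice of cycles subject to degree limits follows \cite{ms}.

\begin{lemma}\label{second host}
The family in Lemma \ref{first host} can be chosen so that each $\Gamma$ has the following further property. Some pairs of edges of $\Gamma$ can be declared \emph{linked}, so that every edge is linked to at most $k$ others and every $4$-cycle of $\Gamma$ contains two linked edges.
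\end{lemma}
\begin{proof}
Start with a graph $W$ from Lemma \ref{first host}, so that $e(W)=O(\mu\Lambda^4)$. Fix a maximal collection $\mathcal H$ of $4$-cycles of $W$ such that any two share at most one edge and no edge lies in more than $h^3$ of them. Call an edge \emph{saturated} if it lies in exactly $h^3$ of them. Let $r=\lceil\mu\rceil$.

Suppose that fewer than $4r$ edges are saturated. Delete them and output the resulting graph $\Gamma$. Link two edges if they lie in a common member of $\mathcal H$. Each edge is linked to at most $3h^3=k$ others. A $4$-cycle of $\Gamma$ without two linked edges could be added to $\mathcal H$, so there is no such cycle.

Otherwise $|\mathcal H|\geq rh^3$. View $\mathcal H$ as a $4$-uniform hypergraph on $E(W)$. We have $\Delta_1(\mathcal H)\leq h^3$ and $\Delta_j(\mathcal H)\leq1$ for $j\geq2$. So Theorem \ref{container} applies with $b=\lceil e(W)/h\rceil=O(\mu/\Lambda^4)$. It gives $e^{O(\mu/\Lambda^3)}$ subgraphs of $W$, each with at most $e(W)-2^{-20}r$ edges, such that every $C_4$-free subgraph of $W$ lies in one of them. We repeat the procedure on each of these subgraphs.

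Every branch of this process ends after $O(\Lambda^4)$ rounds, so $e^{O(\mu\Lambda)}$ graphs are output in total. For a given $G$, there is a branch along which no edge of $G\cap W$ is lost before the last step. At that step fewer than $4r$ edges are lost.
\end{proof}

\subsection{Twins and the proof of Theorem \ref{bipartite}}

Fix a graph $\Gamma$ from Lemma \ref{second host}, and let $K=\sqrt n/\Lambda^{30}$. Two distinct vertices are \emph{twins} if they have at least $K$ common neighbors in $\Gamma$. Let $T$ be the graph on $[n]$ whose edges are the pairs of twins. A $4$-cycle of $\Gamma$ is \emph{generic} if neither of its pairs of opposite vertices is a pair of twins. A path $uxv$ of $\Gamma$ is \emph{bad} if $u$ and $v$ are twins or if the path lies in a generic $4$-cycle. Otherwise it is \emph{good}.

\begin{lemma}\label{twins}
The graph $T$ has maximum degree at most $\Lambda^{57}$, and there are $O(n^2/\Lambda^4)$ bad paths. If $uxv$ and $ux'v$ are distinct good paths, then $x$ and $x'$ are twins.
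\end{lemma}
\begin{proof}
Let $u$ and $v$ be twins, and let $Q$ be the set of common neighbors $x$ for which $ux$ and $vx$ are not linked. If $x,x'\in Q$ are distinct, then the cycle $uxvx'$ shows that one of $ux,vx$ is linked to one of $ux',vx'$. Fixing $x$, we see that $|Q|\leq2k+1\leq K/2$. So each twin $v$ of $u$ gives at least $K/2$ linked pairs of the form $\{ux,vx\}$. At most $Dk$ linked pairs contain an edge at $u$. Hence $u$ has at most $2Dk/K=O(\Lambda^{56})$ twins.

There are at most $nDk$ linked pairs, and every generic cycle contains one. Two disjoint edges of a bipartite graph lie in at most one $4$-cycle, and two adjacent edges lie in at most $K$ generic $4$-cycles. So there are at most $nDkK=O(n^2/\Lambda^4)$ generic cycles. Also, at most $n\Lambda^{57}D$ paths of length two join twins. This bounds the number of bad paths.

In the last assertion, the cycle $uxvx'$ is not generic and $u,v$ are not twins. So $x,x'$ are twins.
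\end{proof}

A \emph{weighting} assigns a number $f(u,x)\in[0,1]$ to each ordered pair of adjacent vertices of $\Gamma$. It is \emph{admissible} if $\sum_{x\in Q}f(u,x)\leq1$ for every vertex $u$ and every clique $Q$ of $T$ contained in $N_\Gamma(u)$. The next lemma is a weighted form of (\ref{kst}).

\begin{lemma}\label{weights}
Every admissible weighting satisfies
\[
\sum_{u\in[n]}\ \sum_{x\in N_\Gamma(u)}\sqrt{f(u,x)}\leq2\phi(A,B)+O(\mu).
\]
\end{lemma}
\begin{proof}
We have
\[
\sum_{x\in B}\Big(\sum_{u\in N_\Gamma(x)}\sqrt{f(u,x)}\Big)^2=\sum_{u,v\in A}\ \sum_{x\in N_\Gamma(u)\cap N_\Gamma(v)}\sqrt{f(u,x)f(v,x)}.
\]
The terms with $u=v$ and the terms from bad paths contribute $O(n^2/\Lambda^4)$. For fixed $u\neq v$, the middle vertices of the good paths from $u$ to $v$ form a clique of $T$, by Lemma \ref{twins}. By admissibility and the Cauchy--Schwarz inequality, these paths contribute at most $1$. So the sum is at most $|A|^2+O(n^2/\Lambda^4)$. A second application of Cauchy--Schwarz gives
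\[
\sum_{u\in A}\ \sum_{x\in N_\Gamma(u)}\sqrt{f(u,x)}\leq|A|\sqrt{|B|}+O(\mu).
\]
Now add the same inequality with $A$ and $B$ exchanged.
\end{proof}

We can now describe $C_4$-free graphs by matchings.

\begin{lemma}\label{decomposition}
There is a family of $2^{o(n^{3/2})}$ pairs $(S,X)$ with the properties below. Here $X\subseteq A\times B$ has size $o(n^{3/2})$, and $S$ is a graph whose edges are identified with distinct elements of $A\times B$.
\begin{enumerate}[(a)]
\item Every $C_4$-free $G\subseteq A\times B$ equals $X\cup M$ for some pair $(S,X)$ and some matching $M$ of $S$.
\item $\Psi(S)\leq\phi(A,B)+o(n^{3/2})$.
\item Let $M$ be any matching of $S$, viewed as a graph on $A\cup B$. After $o(n^2)$ of its paths of length two are discarded, no two of the remaining ones have the same ends.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $\Gamma$ from Lemma \ref{second host} we construct one graph $S$ and $2^{o(n^{3/2})}$ sets $X$. Let $\rho=\lceil\log\Lambda\rceil$. Call a set of vertices \emph{close} if any two of its members have distance at most $\rho$ in $T$. By Lemma \ref{twins}, there are at most $n(\Lambda^{57}+1)^\rho=n^{1+o(1)}$ close pairs.

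For each vertex $u$ we partition $N_\Gamma(u)$ into \emph{blocks}. As long as the remaining part of $N_\Gamma(u)$ has a close subset with more than $\rho$ elements, remove a largest one and call it a \emph{large block}. When this stops, the components of the subgraph of $T$ induced by the remaining vertices are the \emph{small blocks}. A connected set of at most $\rho+1$ vertices is close. So every small block has at most $\rho$ vertices, and all blocks are close. We identify a block $P$ at $u$ with the set of edges $\{ux:x\in P\}$. Each edge of $\Gamma$ then lies in two blocks, one at each end.

Put $f(u,x)=1/|P|$ if $x$ lies in a small block $P$ at $u$, and $f(u,x)=0$ otherwise. A clique of $T$ meets at most one small block at $u$, so $f$ is admissible. Lemma \ref{weights} gives
\begin{equation}\label{small}
\sum_{P\text{ small}}\sqrt{|P|}\leq2\phi(A,B)+O(\mu),
\end{equation}
where the sum runs over the blocks at all vertices.

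Next put $f(u,x)=\frac13|P|^{-3/2}$ if $x$ lies in a large block $P$ at $u$, and $f(u,x)=0$ otherwise. Given a clique of $T$ in $N_\Gamma(u)$, list its members that lie in large blocks in order of removal. When the $j$th from last was removed, a close set of size $j$ was available. So its block has size at least $j$. Since $\sum_{j\geq1}j^{-3/2}<3$, this weighting is admissible too. Lemma \ref{weights} gives $\sum_{P\text{ large}}|P|^{1/4}=O(n^{3/2})$. Large blocks have more than $\rho$ elements and $\rho\to\infty$, so
\begin{equation}\label{large}
\sum_{P\text{ large}}\log_2(1+|P|)=o(n^{3/2}).
\end{equation}

Let the vertices of $S$ be the small blocks. Each edge of $\Gamma$ whose two blocks are both small becomes an edge of $S$ joining these blocks. A block at $u$ and a block at $x$ can be joined only by $ux$, so $S$ is simple. Since $d_S(P)\leq|P|$, part (b) follows from (\ref{small}).

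For (a), choose $\Gamma$ with $|G\setminus\Gamma|=O(\mu)$. If two edges $ux,ux'$ of $G$ lie in the same block, then $\{x,x'\}$ is a close pair. Each close pair arises in this way at most once, since $G$ is $C_4$-free. So after setting aside $O(\mu)$ edges of $G$, we are left with a subgraph of $\Gamma$ that has at most one edge in each block. We also set aside its edges that lie in large blocks. By (\ref{large}) there are $o(n^{3/2})$ of these, and they can be chosen in at most $\prod_{P\text{ large}}(1+|P|)=2^{o(n^{3/2})}$ ways. Let $X$ consist of all edges set aside. The remaining edges of $G$ form a matching of $S$.

For (c), discard the bad paths. If $uxv$ and $ux'v$ were distinct good paths in $M$, then $x$ and $x'$ would be twins. They would then lie in the same small block at $u$, which is impossible since $M$ is a matching of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bipartite}]
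By Lemma \ref{decomposition} and Theorem \ref{matching},
\[
\bip(A,B)\leq\sum_{(S,X)}Z(S)\leq\sum_{(S,X)}2^{\Psi(S)}\leq2^{\phi(A,B)+o(n^{3/2})}.\qedhere
\]
\end{proof}

\section{Counting lattices and the proof of Theorems \ref{main} and \ref{typical}}\label{lattice section}

Throughout this section we write $\nu=n/2$.

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{bipartite}, together with (\ref{phi}) and (\ref{lower}), gives $\bip(n)=2^{(1+o(1))\nu^{3/2}}$. Now apply Proposition \ref{sandwich}.
\end{proof}

For the typical structure we use the term $\eta\,\iota(H)$ in Theorem \ref{matching}. It shows that only those graphs $S$ that consist almost entirely of isolated edges can matter.

\begin{lemma}\label{templates}
There is a family of $2^{o(n^{3/2})}$ tuples $(A,B,E,X)$ such that the following hold.
\begin{enumerate}[(a)]
\item $A\cup B$ is a partition of $[n]$ into parts of size $(1+o(1))\nu$. The set $E\subseteq A\times B$ has size $(1+o(1))\nu^{3/2}$, and $X$ is a set of $o(n^{3/2})$ ordered pairs.
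\item After $o(n^2)$ paths of length two in $E$ are discarded, no two of the remaining ones have the same ends.
\item For all but $o(\lat(n))$ lattices on $[n]$, the set of covering pairs equals $X\cup M$ for some tuple and some $M\subseteq E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem \ref{two parts} and Lemma \ref{decomposition}, and add the covering pairs outside $A\times B$ to $X$. We obtain $2^{o(n^{3/2})}$ tuples $(A,B,S,X)$ such that the set of covering pairs of any lattice has the form $X\cup M$, with $M$ a matching of $S$. Let $\gamma=\gamma(n)$ tend to zero so slowly that $\gamma n^{3/2}\to\infty$ and all the $o(n^{3/2})$ terms so far, including the one in Theorem \ref{main}, are $o(\gamma n^{3/2})$.

If $\iota(S)<(1-\gamma)\nu^{3/2}$, then Theorem \ref{matching} gives $\log_2Z(S)\leq(1-\eta\gamma+o(\gamma))\nu^{3/2}$. All such tuples together account for $o(\lat(n))$ lattices, and we drop them.

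For any other tuple, let $E$ be the set of isolated edges of $S$. Then
\[
(1-\gamma)\nu^{3/2}\leq|E|\leq\Psi(S)\leq\phi(A,B)+o(n^{3/2}).
\]
By (\ref{phi}), the sets $A$, $B$ and $E$ have the stated sizes. Moreover $\Psi(S\setminus E)=\Psi(S)-|E|=o(n^{3/2})$. So $S\setminus E$ has $2^{o(n^{3/2})}$ matchings, each of size $o(n^{3/2})$. We form one tuple for each of these matchings by adding it to $X$. This gives (a) and (c). Since $E$ is a matching of $S$, part (b) follows from Lemma \ref{decomposition}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
Fix a tuple from Lemma \ref{templates}, and let $M$ be a uniformly random subset of $E$. Call an event \emph{rare} if its probability is at most $e^{-cn^{3/2}}$ for large $n$, where $c>0$ does not depend on $n$ or on the tuple. The sum of $2^{|E|}$ over all tuples is $2^{o(n^{3/2})}\lat(n)$. Therefore a rare event accounts for only $o(\lat(n))$ lattices. We fix a small $\varepsilon>0$, and at the end we let it tend to zero slowly.

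We begin with (i). By the Chernoff bound, it is rare for $|M|$ to differ from $|E|/2$ by more than $\varepsilon n^{3/2}$. Parts (a) and (b) of Lemma \ref{templates} give
\[
\sum_{y\in B}d_E(y)=(1+o(1))\nu^{3/2}\qquad\text{and}\qquad\sum_{y\in B}d_E(y)^2\leq(1+o(1))\nu^2.
\]
Hence $\sum_{y\in B}(d_E(y)-\sqrt\nu)^2=o(n^2)$, and all but $o(n)$ vertices of $B$ have $d_E(y)=(1+o(1))\sqrt\nu$. For each such vertex, the probability that $|d_M(y)-\sqrt\nu/2|>\varepsilon\sqrt\nu$ is $e^{-\Omega(\sqrt n)}$. These events are independent, so it is rare for $\varepsilon n$ of them to occur. The same holds for $A$. Since $|X|=o(n^{3/2})$, only $o(n)$ elements lie in more than $\varepsilon\sqrt\nu$ pairs of $X$. This proves (i).

For (ii), let $s=\lceil\varepsilon n\rceil$, and fix a list of $s$ disjoint ordered pairs $(x_i,x_i')$ of distinct elements of $A$. A \emph{connection} is the edge set of a walk of length four in $E$ from some $x_i$ to the corresponding $x_i'$. Put $\theta=\varepsilon/100$. We claim that there are at least $\theta\nu^{3/2}$ pairwise disjoint connections.

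Suppose not, and delete from $E$ the edges of a maximal family of pairwise disjoint connections. The remaining graph $E'$ contains no connection and has at least $(1-5\theta)\nu^{3/2}$ edges. By Cauchy--Schwarz,
\[
\sum_{y\in B}d_{E'}(y)(d_{E'}(y)-1)\geq(1-10\theta-o(1))\nu^2.
\]
By Lemma \ref{templates}(b), at least $(1-11\theta)|A|^2$ ordered pairs of vertices of $A$ have a common neighbor in $E'$. Thus all but at most $22\theta|A|<s$ vertices of $A$ share a neighbor in $E'$ with more than half of the vertices of $A$. For some $i$, both $x_i$ and $x_i'$ have this property. Then some $w\in A$ shares a neighbor with each of them. This gives a connection in $E'$, and the claim is proved.

Each connection has at most four edges. So $M$ contains no connection with probability at most $(15/16)^{\theta\nu^{3/2}}$. On the other hand, suppose that $X\cup M$ is the set of covering pairs of a lattice in which $x_i<x_i'$ for all $i$. Then $M$ contains no connection, by Lemma \ref{basic}(b). There are at most $n^{2s}$ lists, so it is rare to obtain a lattice with $s$ disjoint comparable pairs in $A$.

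When there are no $s$ such pairs, deleting a maximal family of disjoint comparable pairs leaves an antichain $A'\subseteq A$ with $|A\setminus A'|\leq2s$. The dual argument gives an antichain $B'\subseteq B$ with $|B\setminus B'|\leq2s$. Letting $\varepsilon\to0$ slowly, we see that both antichains have size $(\frac12+o(1))n$.

Finally, $M$ is $C_4$-free whenever it consists of covering pairs of a lattice. By (\ref{kst}) and its mirror image, the $o(n)$ deleted elements meet only $o(n^{3/2})$ edges of $M$. Since $|X|=o(n^{3/2})$, all but $o(n^{3/2})$ covering pairs lie in $A'\times B'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bms} J. Balogh, R. Morris, W. Samotij, Independent sets in hypergraphs, {\em J. Amer. Math. Soc.} {\bf 28} (2015), 669--709.

\bibitem{survey} J. Balogh, R. Morris, W. Samotij, The method of hypergraph containers, {\em Proceedings of the International Congress of Mathematicians} (2018); arXiv:1801.04584.

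\bibitem{bw} J. Balogh, A. Zs. Wagner, Further applications of the container method, in {\em Recent Trends in Combinatorics}, Springer, 2016; arXiv:1601.07809.

\bibitem{kr} D. J. Kleitman, B. L. Rothschild, Asymptotic enumeration of partial orders on a finite set, {\em Trans. Amer. Math. Soc.} {\bf 205} (1975), 205--220.

\bibitem{kw80} D. J. Kleitman, K. J. Winston, The asymptotic number of lattices, {\em Ann. Discrete Math.} {\bf 6} (1980), 243--249.

\bibitem{kw82} D. J. Kleitman, K. J. Winston, On the number of graphs without 4-cycles, {\em Discrete Math.} {\bf 41} (1982), 167--172.

\bibitem{kl} W. Klotz, L. Lucht, Endliche Verb\"ande, {\em J. Reine Angew. Math.} {\bf 247} (1971), 58--68.

\bibitem{mss} R. Morris, W. Samotij, D. Saxton, An asymmetric container lemma and the structure of graphs with no induced 4-cycle, {\em J. Eur. Math. Soc.} {\bf 26} (2024).

\bibitem{ms} R. Morris, D. Saxton, The number of $C_{2\ell}$-free graphs, {\em Adv. Math.} {\bf 298} (2016), 534--580.

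\bibitem{pttw} C. Palmer, M. Tait, C. Timmons, A. Zs. Wagner, Tur\'an numbers for Berge-hypergraphs and related extremal problems, {\em Discrete Math.} {\bf 342} (2019), 1553--1563.

\bibitem{st} D. Saxton, A. Thomason, Hypergraph containers, {\em Invent. Math.} {\bf 201} (2015), 925--992.

\bibitem{sv} S. Spiro, J. Verstra\"ete, Counting hypergraphs with large girth, arXiv:2010.01481.

\bibitem{yang1} T. Yang, The number of $C_4$-free graphs, arXiv:2610.39595.

\bibitem{yang2} T. Yang, Hypergraph containers with deferred constraints, arXiv:2611.39808.

\end{thebibliography}

\end{document}
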